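\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{main}{Theorem}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\vr}{\mathbf{r}}
\newcommand{\vX}{\mathbf{X}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\PR}{PR}
\DeclareMathOperator{\AR}{AR}
\DeclareMathOperator{\GR}{GR}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mult}{mult}
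\DeclareMathOperator{\df}{def}

\title[A single-exponential constant for partition and analytic rank]{A single-exponential constant in the relation between partition and analytic rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen and Ye recently proved that the partition rank of a $k$-tensor over a finite field is at most $C_k$ times its analytic rank, removing the logarithm from a bound of Moshkovitz and Zhu. We prove that one can take $C_k=2k^44^k$. The constant must be $\Omega(2^k)$, so this is best possible up to the base of the exponential.

In characteristic at least $k$ we also bound the Schmidt rank by $O(k^7)$ times the analytic rank. This determines, up to a factor polynomial in $k$, the exponent in the $U^k$ inverse theorem for phases of degree $k$. The proofs use Frobenius powers of ideals and a weighted B\'ezout count.
\end{abstract}

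\maketitle

\section{Introduction}

When a system of polynomial equations over a finite field has noticeably more or fewer solutions than a random system, one expects some combination of the equations to be a short sum of products. A similar expectation arises in higher-order Fourier analysis, where a polynomial phase of large Gowers norm should correlate with a phase of lower degree. In high characteristic, quantitative forms of both statements reduce to comparing two ranks of a multilinear form. That comparison is now understood for each fixed degree. This paper concerns its dependence on the degree.

Let $k\ge2$. A \emph{$k$-tensor} over a field $\F$ is a multilinear form $T\colon(\F^n)^k\to\F$. Its \emph{partition rank} $\PR(T)$ \cite{Nas20} is the length of the shortest expression of $T$ as a sum of products of two multilinear forms in complementary nonempty sets of the $k$ arguments. For finite $\F$, its \emph{analytic rank} \cite{GW11} is $\AR(T)=-\log_{|\F|}\E_{\vx}\chi(T(\vx))$, where $\chi$ is a nontrivial additive character and $\vx$ is uniform.

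One always has $\AR(T)\le\PR(T)$ \cite{KZ18,Lov19}. In the other direction, qualitative bounds follow from \cite{GT09,KL08,BhL15}, and polynomial bounds are due to Mili\'cevi\'c \cite{Mil19} and Janzer \cite{Jan20}. Linear bounds were proved for $k=3$ \cite{AKZ21,CM22}, and by Cohen and Moshkovitz \cite{CM23} for fields that are large in terms of $\AR(T)$. Moshkovitz and Zhu \cite{MZ22} showed that over every finite field
\[\PR(T)\le e^{O(k\log\log k)}\AR(T)\bigl(1+\log_{|\F|}(1+\AR(T))\bigr).\]
Finally, Chen and Ye \cite{CY26} proved the partition versus analytic rank conjecture: $\PR(T)\le C_k\AR(T)$ for some $C_k$ depending only on $k$. They do not optimize $C_k$. Their argument has about $k$ elimination stages, and the $j$th may multiply the number of equations by about $2^j$. The constant it gives is therefore $2^{\Omega(k^2)}$, even before its other ingredients are counted.

Our main result is a linear bound with a single-exponential constant. Throughout, $q=|\F|$ and $\theta=q/(q-1)$.

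\begin{main}\label{main:main}
Every $k$-tensor $T$ over a finite field satisfies
\[\PR(T)\le 2k^4\,4^k\AR(T).\]
Moreover, $\PR(T)\le4k^5(2\theta)^k\AR(T)$.
\end{main}

Exponential growth is unavoidable. The diagonal tensor $\sum_{j=1}^n x_{1,j}\cdots x_{k,j}$ over $\F_2$ has partition rank $n$ \cite{Nas20}, while
\begin{equation}\label{eq:diag}
\AR=-n\log_2(1-2^{1-k})\le\frac{n}{(2^{k-1}-1)\ln2}.
\end{equation}
Thus the best possible constant satisfies $(2^{k-1}-1)\ln 2\le C_k\le2k^44^k$, and in particular $C_k=2^{\Theta(k)}$. We do not determine the base of the exponential.

In high characteristic, the exponential factor disappears if the factors in the decomposition need not be multilinear. The \emph{(Schmidt) rank} $\rk(P)$ of a polynomial of degree $k\ge2$ is the least number of products of two forms of positive degree whose sum is the degree-$k$ part of $P$. Viewing a tensor as a polynomial in $kn$ variables, we have $\rk(T)\le\PR(T)$.

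\begin{main}\label{main:schmidt}
Every $k$-tensor $T$ over a finite field of characteristic at least $k$ satisfies
\[\rk(T)\le44k^7\AR(T).\]
\end{main}

\subsection{Applications}
The reductions used in \cite{MZ22} turn Theorem~\ref{main:schmidt} into explicit statements about polynomials. Give constants rank $0$ and polynomials of degree one rank $\infty$. The rank of a tuple of polynomials is the least rank of a nontrivial linear combination.

\begin{mcor}\label{cor:equi}
Let $\F$ be a finite field of characteristic greater than $k\ge2$. If $P=(P_1,\dots,P_m)$ has degree at most $k$ and rank $r<\infty$, then
\[\bigl|\Pr_x[P(x)=0]-q^{-m}\bigr|\le q^{-r/(22k^72^k)}.\]
\end{mcor}

For a prime $p$ let $\omega=e^{2\pi i/p}$. Given $f\colon\F_p^n\to\mathbb{C}$, write $\|f\|_{U^k}$ for its Gowers norm, and let $\|f\|_{u^k}=\max_{\deg P'<k}|\E_xf(x)\omega^{-P'(x)}|$.

\begin{mcor}\label{cor:gowers}
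If $p>k\ge2$ and $f=\omega^P$ with $\deg P=k$, then
\[\|f\|_{u^k}\ge\|f\|_{U^k}^{\,44k^72^k}.\]
No exponent smaller than $2^{k-1}$ is valid for all such $p$ and $P$.
\end{mcor}

\subsection*{Towers and defect}
Moshkovitz and Zhu study a tensor through a random walk that resamples one argument at a time inside the zero set. The walk solves a triangular system of multilinear equations, which we call a \emph{tower}. Each step solves a linear system, of rank $r_i$ say, so one expects the variety defined by the tower to have codimension $\sum_ir_i$ at the endpoint. We call the excess of the true codimension over this value the \emph{defect}.

The method of \cite{MZ22} needs the ranks $r_i$ to equal their generic values, and this forces the field to grow with $\AR(T)$. We need only that the defect is a small fraction of $\sum_ir_i$. We show that a field of size $2^{O(k^2)}$ suffices for this.

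\subsection*{Proof overview}
The \emph{geometric rank} $\GR(T)$ \cite{KMZ20} is the codimension of the variety of all $(x_1,\dots,x_{k-1})$ over $\overline\F$ with $T(x_1,\dots,x_{k-1},\cdot)=0$. It does not change under field extension, so it lets us move between fields. Our first technical result compares it with the analytic rank.

\begin{theo}[$\GR$ vs.\ $\AR$]\label{theo:GR}
Every $k$-tensor $T$ over a finite field satisfies
\[\GR(T)\le(k-1)(1+\theta+\dots+\theta^{k-2})\AR(T).\]
\end{theo}

The diagonal tensor has geometric rank $n$, so by \eqref{eq:diag} this is sharp over $\F_2$ up to a factor $(k-1)/\ln2$. Earlier comparisons \cite{CY24,MZ24,BL24} pass through an extension field, and the constant in \cite{BL24} is $e^{O(k\log\log k)}$. Our proof stays in $\F$. It tracks, along the walk, the nilpotency index of the ideal of $T$ modulo a Frobenius power of the ideal of the origin.

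The second technical result treats fields that are large in terms of $k$ alone.

\begin{theo}[$\PR$ vs.\ $\AR$ over large fields]\label{theo:large}
Let $\varepsilon\in(0,1]$. Every $k$-tensor $T$ over a finite field with $q\ge(16^k/\varepsilon)^{2k}$ satisfies
\[\PR(T)\le(2^{k-1}-1+\varepsilon)\AR(T).\]
\end{theo}

The same inequality is proved in \cite{MZ22} when $q\ge\Omega_k((\AR(T)+1)^{k-2}/\varepsilon)$. To prove Theorem~\ref{theo:large}, we expand $T$ around an endpoint of small defect. This writes $T$ as a tensor of small partition rank plus a remainder whose geometric rank is controlled by the defect, and we repeat with the remainder.

The strategy of subtracting a partial decomposition and iterating is due to Moshkovitz and Zhu \cite{MZ26}, and it is also the strategy of \cite{CY26}. Extracting decompositions from local expansions goes back to Schmidt \cite{Sch85}; see also \cite{KLP24,CM23}. The new ingredients here are the bound on the defect, which handles all levels of the tower at once, and the proof of Theorem~\ref{theo:GR}. We do not use the results of \cite{CY26}.

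\subsection*{Outline}
Section~\ref{sec:prelim} fixes notation and lists the results we quote. Section~\ref{sec:example} is an informal discussion of small $k$. Towers are defined in Section~\ref{sec:towers}, and Theorem~\ref{theo:GR} is proved in Section~\ref{sec:GR}. Section~\ref{sec:defect} bounds the defect, and Section~\ref{sec:PR} deduces Theorem~\ref{theo:large}. The main theorems and their corollaries follow in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Tensors as multilinear maps}
Put $d=k-1$. We identify a $d$-linear map $T\colon V^d\to W$ with the $k$-tensor $(\vx,w)\mapsto\langle w,T(\vx)\rangle$, where $w\in W^*$. Here $V=\F^n$ and $W$ is any finite-dimensional space; adding unused variables to equalize the dimensions changes none of the ranks. The arguments $x_1,\dots,x_d$ are called \emph{blocks}. We write $\vx_S$, $\vx_{\le i}$, $\vx_{>i}$ and so on for subtuples of $\vx$, and $[d]=\{1,\dots,d\}$.

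Let $Z(T)$ and $\overline Z(T)$ be the zero sets of $T$ over $\F$ and $\overline\F$. Then
\[q^{-\AR(T)}=|Z(T)|/q^{dn}\qquad\text{and}\qquad\GR(T)=\codim\overline Z(T).\]
The partition rank is the least number of terms $g(\vx_S)h(\vx_{[d]\setminus S})$ that sum to $T$, where $\emptyset\ne S\subseteq[d]$, $g$ is a multilinear form, and $h$ is a $W$-valued multilinear map.

We use the following theorem of Baily and Lampert.

\begin{lemma}[{\cite[Theorem 2.5]{BL24}}]\label{lem:BL}
Every $d$-linear map $T$ over a finite field satisfies $\AR(T)\le d\GR(T)$.
\end{lemma}

Write $T^\K$ for $T$ regarded over an extension $\K$ of $\F$.

\begin{lemma}[see \cite{CM23}]\label{lem:ext}
If $[\K:\F]=\ell$, then $\PR(T)\le\ell\PR(T^\K)$ and $\rk(T)\le\ell\rk(T^\K)$.
\end{lemma}
\begin{proof}
Expand the first factor of each product in a basis of $\K$ over $\F$. Then apply to all coefficients an $\F$-linear map $\K\to\F$ that fixes $1$.
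\end{proof}

\subsection{Multiplicities and dimension}
Let $\mult_b(c)$ be the order of vanishing of a polynomial $c$ at a point $b$.

\begin{lemma}[\cite{DKSS13}]\label{lem:SZ}
If $c\in\F[a_1,\dots,a_m]$ is nonzero and $b\in\F^m$ is uniform, then $\E_b\mult_b(c)\le\deg(c)/q$.
\end{lemma}

Varieties are taken over $\overline\F$ and may be reducible. For $x\in Y$, we let $\dim_xY$ be the largest dimension of a component of $Y$ through $x$, and $\codim_xY$ the corresponding codimension. We use the following standard facts about subvarieties of open subsets of affine space (see \cite{Mum99,Ful98}).
\begin{itemize}
\item $\codim_x(Y\cap Y')\le\codim_xY+\codim_xY'$. Intersecting with a graph, it follows that $\codim_uL^{-1}(Y)\le\codim_{L(u)}Y$ for every affine-linear map $L$.
\item The tangent cone of $Y$ at $x$ has dimension $\dim_xY$. This cone is the common zero set of the lowest-order Taylor terms of the functions that are regular at $x$ and vanish on $Y$.
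\item (B\'ezout) The number of isolated common zeros of $N$ polynomials in $N$ variables is at most the product of their degrees.
\end{itemize}

The last fact has a well-known weighted form.

\begin{lemma}\label{lem:bezout}
Give the variables $y_1,\dots,y_N$ positive integer weights $w_1,\dots,w_N$. If $f_1,\dots,f_N\in\overline\F[y]$ have weighted degrees at most $\delta_1,\dots,\delta_N$, then they have at most $\prod_j\delta_j/\prod_jw_j$ isolated common zeros.
\end{lemma}
\begin{proof}
Choose a univariate polynomial $P_j$ of degree $w_j$ with nonzero derivative. After adding a general constant, none of its critical values is the $j$th coordinate of an isolated zero. Substitute $y_j=P_j(u_j)$. Each isolated zero gives $\prod_jw_j$ isolated zeros of a system whose ordinary degrees are at most $\delta_1,\dots,\delta_N$.
\end{proof}

\section{A Motivating Example: From 3-Tensors to 4-Tensors}\label{sec:example}

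Nothing in this section is needed later. We first recall the argument of \cite{MZ26} for a bilinear map $T$. Restrict the first block to a subspace $U$ of codimension $r_1$, and let $g$ be the generic rank of the matrix $T(x,\cdot)$ on $U$. If this matrix has rank $r_2$ at $x_1\in U$, then its $g\times g$ minors vanish to order at least $g-r_2$ at $x_1$. For uniform $x_1$, Lemma~\ref{lem:SZ} gives $g\le\theta\E r_2$. This has two consequences. First, $\GR(T)\le r_1+\theta\E r_2$. Second, when $q$ is large, $r_2$ is usually close to $g$, and removing $r_1+2r_2$ products leaves a matrix of linear forms of generic rank at most $g-r_2$.

For trilinear maps, the second block ranges over a kernel that moves with $x_1$, and the comparison with generic ranks breaks down. Take $x_1=(s,t)\ne0$ and $x_2=(v_0,\dots,v_b)$ with $b>q$, subject to $sv_{j+1}=tv_j$ for $0\le j<b$. Then $x_2$ is proportional to $(s^b,s^{b-1}t,\dots,t^b)$. The form $v_1-v_q$ vanishes at all such solutions over $\F$, but not at all those over $\overline\F$. Hence the matrix $(v_1-v_q)\mathrm{Id}$ has rank zero at the rational solutions and arbitrarily large generic rank.

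However, one more equation kills this matrix. So the discrepancy is small if we measure it by codimension instead of rank. Sections~\ref{sec:GR} and~\ref{sec:defect} generalize the two consequences above in this spirit.

\section{Towers}\label{sec:towers}

For $\vr\in\NN^d$, write $|\vr|=\sum_ir_i$ and $\|\vr\|=\sum_i2^{i-1}r_i$.

\begin{definition}[tower]
A \emph{tower over $T$} is a tuple $G=(G_1,\dots,G_d)$ of multilinear maps $G_i\colon V^i\to W$ with $G_d=T$. Let $Z(G)$ and $\overline Z(G)$ be the solution sets, over $\F$ and $\overline\F$, of the system $G_i(\vx_{\le i})=0$, $i\in[d]$. For $\vx\in Z(G)$, put
\[r_i(\vx)=\rank G_i(\vx_{<i},\cdot)\qquad\text{and}\qquad\df(\vx)=\codim_{\vx}\overline Z(G)-|\vr(\vx)|.\]
We call $\df(\vx)$ the \emph{defect} of $G$ at $\vx$.
\end{definition}

\begin{definition}[walk]
The \emph{walk} of $G$ is the random point $\vX\in Z(G)$ obtained by choosing $X_i$ uniformly from $\ker G_i(\vX_{<i},\cdot)$, for $i=1,\dots,d$ in turn.
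\end{definition}

For every $\vx\in Z(G)$ we thus have
\begin{equation}\label{eq:prob}
\Pr[\vX=\vx]=q^{|\vr(\vx)|-dn}.
\end{equation}

Each $\vz\in Z(T)$ gives a tower $G^{\vz}$ over $T$, namely $G^{\vz}_i(\vy_{\le i})=T(\vy_{\le i},\vz_{>i})$. Its walk is the resampling process of \cite[Section 6]{MZ22}, with the order of the blocks reversed. The next proposition comes from there, and we include the short proof.

\begin{prop}[\cite{MZ22}]\label{prop:walk}
Let $\vz\in Z(T)$ be uniform, and let $\vX$ be the walk of $G^{\vz}$. Then $\E r_i(\vX)\le\AR(T)$ for all $i\in[d]$.
\end{prop}
\begin{proof}
Given the other blocks, the $i$th block of a uniform point of $Z(T)$ is uniform in the kernel of the linear map that those blocks determine. Resampling it from this kernel therefore preserves the uniform distribution. By induction, $(\vX_{<i},\vz_{\ge i})$ is uniform in $Z(T)$.

A choice of the blocks other than the $i$th for which the linear map has rank $r$ extends to exactly $q^{n-r}$ points of $Z(T)$. Hence $\E q^{r_i(\vX)}=q^{dn}/|Z(T)|=q^{\AR(T)}$. Now apply Jensen's inequality.
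\end{proof}

\section{Geometric Rank is Bounded by Analytic Rank}\label{sec:GR}

Let $Q$ be a power of the characteristic. In a polynomial ring $\F[y_1,\dots,y_N]$, write $\mm=(y_1,\dots,y_N)$ and $\mm^{[Q]}=(y_1^Q,\dots,y_N^Q)$. For an ideal $I\subseteq\mm$, define
\[\nu_Q(I)=\max\{s\ge0: I^s\not\subseteq\mm^{[Q]}\}.\]
Here $I^0=(1)$, so $\nu_Q(0)=0$. These numbers were introduced in \cite{MTW05}, and the limit of $\nu_Q(I)/Q$ is the $F$-pure threshold of Takagi and Watanabe \cite{TW04}.

The ideal $\mm^{[Q]}$ contains the $Q$th power of every linear form. Consequently $\nu_Q$ does not depend on the choice of linear coordinates, and it does not increase on restriction to a linear subspace. It is also unchanged by field extension.

\subsection{Comparison with codimension}
The first two lemmas are standard (cf.\ \cite{TW04}).

\begin{lemma}\label{lem:nu-lower}
Suppose $I$ is generated by forms of degree $d$ and its zero set has codimension $c$. Then $\nu_Q(I)\ge cQ/d-O_I(1)$.
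\end{lemma}
\begin{proof}
We may assume $c>0$. Over $\overline\F$, restrict to a $c$-dimensional linear subspace that meets the zero set only at the origin. The restricted ideal $J\subseteq\overline\F[y_1,\dots,y_c]$ contains all forms of degree at least $D$, for some $D$. Since $J$ is generated in degree $d$, induction on $s\ge1$ shows that $J^s$ contains all forms of degree at least $D+(s-1)d$. So whenever $D+(s-1)d\le c(Q-1)$, the ideal $J^s$ contains $(y_1\cdots y_c)^{Q-1}\notin\mm^{[Q]}$.
\end{proof}

\begin{lemma}\label{lem:nu-restrict}
If $U$ is a linear subspace of codimension $r$, then $\nu_Q(I)\le rQ+\nu_Q(I|_U)$.
\end{lemma}
\begin{proof}
Take $U=\{y_1=\dots=y_r=0\}$. Then $I\subseteq(y_1,\dots,y_r)+I'$, where $I'$ is generated by $I|_U\subseteq\F[y_{r+1},\dots,y_N]$. A product lies in $\mm^{[Q]}$ if it has more than $r(Q-1)$ factors from the first ideal, or more than $\nu_Q(I|_U)$ factors from the second.
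\end{proof}

\subsection{Random specialization}
The next lemma is the key step. It extends to $\nu_Q$ the inequality between average and generic matrix rank recalled in Section~\ref{sec:example}.

\begin{lemma}\label{lem:nu-SZ}
Let $a=(a_1,\dots,a_m)$ and $y=(y_1,\dots,y_N)$. Suppose $I\subseteq\F[a,y]$ is generated by polynomials $f_j(a,y)$ that have total degree at most one in $a$ and satisfy $f_j(a,0)=0$. For $b\in\F^m$, let $I_b\subseteq\F[y]$ be generated by the $f_j(b,y)$. Then, for uniform $b$,
\[\nu_Q(I)\le\theta\E_b\nu_Q(I_b).\]
\end{lemma}
\begin{proof}
Let $s=\nu_Q(I)$. Some product $F$ of $s$ generators contains a monomial $a^\alpha y^\beta$ with all exponents less than $Q$. The coefficient $c(a)$ of $y^\beta$ in $F$ is then a nonzero polynomial of degree at most $s$.

Fix $b$ and let $\mu=\mult_b(c)$. Write each factor of $F$ as
\[f_j(a,y)=f_j(b,y)+\sum_l(a_l-b_l)f_{j,l}(y),\]
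and expand $F$ as a polynomial in $a-b$ with coefficients in $\F[y]$. The coefficient of every monomial of degree $\mu$ lies in $I_b^{s-\mu}$. By the definition of $\mu$, one of these coefficients contains $y^\beta$, so it lies outside $(y_1^Q,\dots,y_N^Q)$. Thus $\nu_Q(I_b)\ge s-\mult_b(c)$. Lemma~\ref{lem:SZ} now gives $\E_b\nu_Q(I_b)\ge s-s/q$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:GR}}
Let $\vz$ and $\vX$ be as in Proposition~\ref{prop:walk}. For $0\le i\le d$, let $I_i\subseteq\F[\vy_{>i}]$ be generated by the coordinates of $T(\vX_{\le i},\vy_{>i})$. Thus $I_0$ is generated by the coordinates of $T$, and $I_d=0$.

Condition on $\vz$ and $\vX_{<i}$. Restrict $I_{i-1}$ to the subspace on which $y_i\in\ker G^{\vz}_i(\vX_{<i},\cdot)$, which has codimension $r_i(\vX)$. The restricted generators are linear in $y_i$. For $i<d$ they vanish when $\vy_{>i}=0$, and for $i=d$ they vanish identically. Since $X_i$ is uniform in the kernel, Lemmas~\ref{lem:nu-restrict} and~\ref{lem:nu-SZ} give
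\[\nu_Q(I_{i-1})\le Q\,r_i(\vX)+\theta\E\bigl[\nu_Q(I_i)\mid\vz,\vX_{<i}\bigr].\]
Taking expectations, iterating, and using Proposition~\ref{prop:walk}, we obtain
\[\nu_Q(I_0)\le Q\sum_{i=1}^d\theta^{i-1}\E r_i(\vX)\le Q\AR(T)\sum_{i=1}^d\theta^{i-1}.\]
By Lemma~\ref{lem:nu-lower}, the left side is at least $Q\GR(T)/d-O_T(1)$. Divide by $Q$ and let $Q\to\infty$. \qed

\section{The Defect is Usually Small}\label{sec:defect}

In this section $G$ is any tower, $\vX$ is its walk, and $A\ge2$ is an integer. We prove the following.

\begin{theo}\label{theo:defect}
If $q\ge16A^{2d}$, then $\Pr\bigl[\df(\vX)>|\vr(\vX)|/A\bigr]\le1/A$.
\end{theo}

A rational point with rank vector $\vr$ can be isolated by $|\vr|$ equations of the tower together with $dn-|\vr|$ combinations of the field equations $y-y^q$. If its defect is at least $m$, then $m$ of the field equations can be traded for further equations of the tower, which have much smaller degree. B\'ezout's inequality then shows that such points are rare.

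With ordinary degrees, this count loses a factor of up to $d^{|\vr|}$, and would require $q$ to be exponential in $A$. We avoid the loss by weighting the blocks so that each $G_i$ has almost the same degree as a linear form in its last block.

\subsection{Counting points of given defect}

\begin{prop}\label{prop:count}
Let $\lambda=A/(A-1)$. For every $\vr\in\NN^d$ and integer $m\ge1$,
\[\Pr\bigl[\vr(\vX)=\vr\text{ and }\df(\vX)\ge m\bigr]\le\lambda^{|\vr|}\Bigl(\frac{2A^{d-1}}{q}\Bigr)^m.\]
\end{prop}
\begin{proof}
Let $B$ be the finite set of $\vx\in Z(G)$ with $\vr(\vx)=\vr$ and $\df(\vx)\ge m$. We may assume $B\ne\emptyset$. Put $D=dn-|\vr|$, so that
\begin{equation}\label{eq:dimB}
0\le\dim_{\vx}\overline Z(G)\le D-m\qquad\text{for all }\vx\in B.
\end{equation}
Give each variable in block $i$ the weight $w_i=A^{i-1}$. The coordinates of $G_i$ then have weighted degree at most $w_1+\dots+w_i\le\lambda w_i$.

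We construct $dn$ polynomials over $\overline\F$ that have every point of $B$ as an isolated common zero. Each choice below is subject to finitely many nonempty Zariski-open conditions, so it can be made for all points of $B$ at once.

\emph{Step 1: isolating the points of $B$.} For each $i$, choose $r_i$ linear combinations of the coordinates of $G_i$ whose differentials with respect to block $i$ are independent at every $\vx\in B$. Let $Y_0$ be the zero set of these $|\vr|$ polynomials. Their Jacobian is block triangular of rank $|\vr|$, so $\dim_{\vx}Y_0=D$ for $\vx\in B$.

The polynomial $y_{i,j}-y_{i,j}^q$ vanishes on $B$ and has differential $dy_{i,j}$. So for each $i$ we can choose $n-r_i$ linear combinations of these polynomials whose differentials complete the previous $r_i$ to a basis in block $i$, at every $\vx\in B$. List all the combinations as $h_1,\dots,h_D$, in order of nonincreasing $i$. The equations of $Y_0$ together with the $h_j$ have an invertible Jacobian on $B$. Hence
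\begin{equation}\label{eq:isolated}
\text{every $\vx\in B$ is an isolated point of }Y_0\cap\{h_1=\dots=h_D=0\}.
\end{equation}
If $h_j$ belongs to block $i$, its weighted degree is at most $\delta_j:=qw_i$. Note that $\delta_1\ge\dots\ge\delta_D\ge q$.

\emph{Step 2: using the defect.} We choose linear combinations $f_1,\dots,f_m$ of the coordinates of $G_1,\dots,G_d$ such that $Y_j=Y_0\cap\{f_1=\dots=f_j=0\}$ has dimension at most $D-j$ at every point of $B$. Suppose $Y_j$ has been constructed and $j<m$. By \eqref{eq:dimB}, no $(D-j)$-dimensional component of $Y_j$ that meets $B$ is contained in $\overline Z(G)$. A general combination $f_{j+1}$ therefore vanishes identically on none of them, as required. Each $f_j$ has weighted degree at most $\lambda w_d\le2A^{d-1}$.

\emph{Step 3: discarding $m$ field equations.} For $j=1,\dots,D-m$, we choose
\[h_j'=h_j+\sum_{l>j}c_{j,l}h_l\]
such that $Y_m\cap\{h_1'=\dots=h_j'=0\}$ has dimension at most $D-m-j$ at every point of $B$. Suppose $h_1',\dots,h_{j-1}'$ have been chosen. Together with $h_j,\dots,h_D$, they span the same space as $h_1,\dots,h_D$. Consider a positive-dimensional component of $Y_m\cap\{h_1'=\dots=h_{j-1}'=0\}$ that meets $B$. By \eqref{eq:isolated}, some $h_l$ with $l\ge j$ does not vanish identically on it. So general coefficients $c_{j,l}$ have the required property. By our ordering, $h_j'$ has weighted degree at most $\delta_j$.

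The equations of $Y_0$, the $f_j$ and the $h_j'$ form a system of $|\vr|+m+(D-m)=dn$ polynomials, and every point of $B$ is an isolated zero of it. Moreover,
\[\delta_1\cdots\delta_{D-m}\le q^{-m}\prod_i(qw_i)^{n-r_i}.\]
Lemma~\ref{lem:bezout} now gives
\[|B|\le\frac{\prod_i(\lambda w_i)^{r_i}\cdot(2A^{d-1})^m\cdot q^{-m}\prod_i(qw_i)^{n-r_i}}{\prod_iw_i^n}
=\lambda^{|\vr|}\Bigl(\frac{2A^{d-1}}{q}\Bigr)^mq^D.\]
By \eqref{eq:prob}, each point of $B$ has probability $q^{-D}$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:defect}}
If $\df(\vX)>|\vr(\vX)|/A$, then $m=\df(\vX)$ is a positive integer with $|\vr(\vX)|<mA$. There are at most $(mA)^d\le A^{md}$ vectors $\vr$ with $|\vr|<mA$. Since $\lambda^A\le4$, each of them satisfies $\lambda^{|\vr|}\le4^m$. By Proposition~\ref{prop:count}, the probability in question is at most
\[\sum_{m\ge1}\Bigl(\frac{8A^{2d-1}}{q}\Bigr)^m\le\sum_{m\ge1}(2A)^{-m}\le\frac1A.\]
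This proves the theorem. \qed

\section{Partition Rank is Bounded by Analytic Rank over Large Fields}\label{sec:PR}

We now turn a point of small defect into a partial decomposition.

\begin{theo}\label{theo:partial}
Let $G$ be a tower over $T$ and let $\vx\in Z(G)$. There is a $d$-linear map $T'\colon V^d\to W$ over $\F$ with
\[\PR(T-T')\le\|\vr(\vx)\|\qquad\text{and}\qquad\GR(T')\le2^d\df(\vx).\]
\end{theo}

\subsection{A rational decomposition}
We first allow rational functions. The construction composes projections onto kernels, of the kind used in \cite{MZ22,CY26}, one for each level of the tower.

\begin{lemma}\label{lem:chart}
Let $G$ be a tower over $T$, let $\vx\in Z(G)$, and let $\vr=\vr(\vx)$. Then
\begin{equation}\label{eq:rational}
T=\sum_{i=1}^d\sum_{j=1}^{r_i}g_{ij}h_{ij}+R,
\end{equation}
where the $g_{ij}$ are rational functions and the $h_{ij}$ and $R$ are $W$-valued rational maps. All of them are defined over $\F$ and regular at $\vx$, and they satisfy the following.
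\begin{enumerate}
\item $g_{ij}$ depends only on blocks $1,\dots,i$, and $g_{ij}(\vx)=0$.
\item $h_{ij}$ does not depend on block $i$.
\item $R(\vx)=0$ and $\codim_{\vx}\{R=0\}\le\df(\vx)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a complement $C_i$ to $\ker G_i(\vx_{<i},\cdot)$ in $V$. Choose also a linear map $\pi_i\colon W\to\F^{r_i}$ that is injective on the image of $G_i(\vx_{<i},\cdot)$. Then
\[M_i(\vy_{<i})=\pi_iG_i(\vy_{<i},\cdot)|_{C_i}\colon C_i\to\F^{r_i}\]
is invertible at $\vy_{<i}=\vx_{<i}$. Define $\varphi=(\varphi_1,\dots,\varphi_d)$ recursively by
\[\varphi_i(\vy)=y_i-M_i(\varphi_{<i}(\vy))^{-1}\,\pi_iG_i(\varphi_{<i}(\vy),y_i).\]
Let $\Omega$ be the open set of points over $\overline\F$ at which all these inverses exist. Induction on $i$ shows that:
\begin{itemize}
\item $\varphi_i$ depends only on $\vy_{\le i}$, and $y_i-\varphi_i(\vy)$ takes values in $C_i\otimes\overline\F$;
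\item $\vx\in\Omega$, and $\varphi$ fixes every point of $\overline Z(G)\cap\Omega$;
\item $\Omega$ and $\varphi$ are invariant under translation by $\overline C=\prod_i(C_i\otimes\overline\F)$.
\end{itemize}
For the last property, note that adding $c\in C_i\otimes\overline\F$ to $y_i$ also adds $c$ to the term being subtracted.

Put $R=T\circ\varphi$. By multilinearity,
\[T(\vy)-R(\vy)=\sum_{i=1}^dT\bigl(\varphi_{<i}(\vy),\,y_i-\varphi_i(\vy),\,\vy_{>i}\bigr).\]
Fix a basis $(c_{ij})_j$ of $C_i$. Define $g_{ij}$ by $y_i-\varphi_i(\vy)=\sum_jg_{ij}(\vy)c_{ij}$, and put $h_{ij}(\vy)=T(\varphi_{<i}(\vy),c_{ij},\vy_{>i})$. This gives \eqref{eq:rational}, (1), (2), and $R(\vx)=0$.

Let $Z_0$ be a component of $\overline Z(G)$ through $\vx$ of largest dimension. For $\vy\in Z_0\cap\Omega$ and $\mathbf c\in\overline C$ we have $\varphi(\vy+\mathbf c)=\vy$. So the addition map on $(Z_0\cap\Omega)\times\overline C$ is injective, and $R$ vanishes on its image. This image is irreducible, contains $\vx$, and has dimension $\dim Z_0+|\vr|=dn-\df(\vx)$. This proves (3).
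\end{proof}

\subsection{Multilinear Taylor coefficients}
The next lemma is an analogue for codimension of a rank inequality of Moshkovitz and Zhu \cite[Proposition 3.7]{MZ26}, and it uses a similar alternating sum.

\begin{lemma}\label{lem:taylor}
Let $R$ be a $W$-valued rational map on a vector space $E$. Suppose that $R$ is regular at $x$, that $R(x)=0$, and that $\codim_x\{R=0\}\le e$. Given linear maps $L_1,\dots,L_d\colon U\to E$, let $R'(u_1,\dots,u_d)$ be the part of multidegree $(1,\dots,1)$ in the Taylor series of $R(x+\sum_iL_iu_i)$. Then $\GR(R')\le2^de$.
\end{lemma}
\begin{proof}
For $S\subseteq[d]$, let $R_S(\mathbf u)=R(x+\sum_{i\in S}L_iu_i)$. The zero set of each $R_S$ has codimension at most $e$ at the origin. Their intersection $Y$ therefore has codimension at most $2^de$ there.

The map $\Delta=\sum_S(-1)^{d-|S|}R_S$ vanishes on $Y$. By inclusion--exclusion, its Taylor series consists of those monomials of $R_{[d]}$ that involve all $d$ blocks. Thus $\Delta$ equals $R'$ plus terms of degree greater than $d$. Each nonzero coordinate of $R'$ is therefore the lowest-order term of a function vanishing on $Y$. It follows that $R'$ vanishes on the tangent cone of $Y$ at the origin, which has codimension at most $2^de$.
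\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:partial}]
Evaluate \eqref{eq:rational} at $\vx+\vy$, expand in $\vy$, and keep the part of multidegree $(1,\dots,1)$. The left side gives $T(\vy)$. The term $R$ gives a $d$-linear map $T'$ over $\F$. Lemma~\ref{lem:taylor}, with $L_i\colon V\to V^d$ the inclusion of the $i$th block, shows that $\GR(T')\le2^d\df(\vx)$.

The term $g_{ij}h_{ij}$ gives $\sum_{S\subseteq[d]}(g_{ij})_S(h_{ij})_{[d]\setminus S}$. Here a subscript $S$ denotes the part of degree one in each block of $S$ and degree zero in the others. By (1) and (2) of Lemma~\ref{lem:chart}, only the $2^{i-1}$ sets with $i\in S\subseteq[i]$ contribute. Each contributes a tensor of partition rank at most one. Hence $\PR(T-T')\le\sum_i2^{i-1}r_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:large}}
Let $A=\lceil8d\cdot8^d/\varepsilon\rceil$ and $\gamma=2d4^d/A$. Then $1/A\le\gamma\le\varepsilon/2^{d+2}$. Also $A\le16^k/\varepsilon$, so $q\ge16A^{2d}$.

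Choose $\vz$ and $\vX$ as in Proposition~\ref{prop:walk}, so that $\E\|\vr(\vX)\|\le(2^d-1)\AR(T)$. By Theorem~\ref{theo:defect}, the event $\df(\vX)\le|\vr(\vX)|/A$ has probability at least $1-1/A$. Conditioning on it, we find a tower over $T$ and a point $\vx$ with
\[\|\vr(\vx)\|\le\frac{2^d-1}{1-1/A}\AR(T)\qquad\text{and}\qquad\df(\vx)\le\frac{\|\vr(\vx)\|}{A}\le\frac{2^{d+1}}{A}\AR(T).\]
Theorem~\ref{theo:partial} and Lemma~\ref{lem:BL} now give $T'$ with
\[\PR(T-T')\le\frac{2^d-1}{1-\gamma}\AR(T)\qquad\text{and}\qquad\AR(T')\le d\,2^d\df(\vx)\le\gamma\AR(T).\]

Repeat with $T'$ in place of $T$. There are finitely many $d$-linear maps $V^d\to W$, and only the zero map has analytic rank zero. So the remainder is eventually zero. Summing the geometric series,
\[\PR(T)\le\frac{2^d-1}{(1-\gamma)^2}\AR(T)\le(2^d-1)(1+4\gamma)\AR(T)\le(2^d-1+\varepsilon)\AR(T).\]
This proves the theorem. \qed

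\section{Proofs of Main Results}\label{sec:main}

Let $\K$ be the extension of $\F$ of degree $8k^2$. Then $|\K|\ge(16^k)^{2k}$, so Theorem~\ref{theo:large} applies over $\K$ with $\varepsilon=1$. Together with Lemma~\ref{lem:BL}, it shows that every $d$-linear map $T'$ over $\K$ satisfies
\begin{equation}\label{eq:overK}
\PR(T')\le d\,2^d\GR(T').
\end{equation}

\subsection{Proof of Theorem~\ref{main:main}}
Since $\GR(T^\K)=\GR(T)$, Lemma~\ref{lem:ext} and \eqref{eq:overK} give
\begin{equation}\label{eq:PRGR}
\PR(T)\le4k^3\,2^k\GR(T).
\end{equation}
As $1<\theta\le2$, Theorem~\ref{theo:GR} gives both $\GR(T)\le k2^{k-1}\AR(T)$ and $\GR(T)\le k^2\theta^k\AR(T)$. Substituting these into \eqref{eq:PRGR} proves the two inequalities. \qed

\begin{remark}
The geometric rank is at most the partition rank over $\overline\F$. So \eqref{eq:PRGR} also shows that passing from a finite field to its algebraic closure lowers the partition rank by a factor of at most $4k^32^k$.
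\end{remark}

\subsection{Proof of Theorem~\ref{main:schmidt}}
We expand \eqref{eq:rational} by total degree instead of multidegree, as is done over algebraically closed fields in \cite{KLP24}. Work over $\K$, and let $A=8d\cdot8^d$. As in the proof of Theorem~\ref{theo:large}, Proposition~\ref{prop:walk} and Theorem~\ref{theo:defect} give a tower over $T^\K$ and a point $\vx$ whose rank vector $\vr$ satisfies
\[|\vr|\le2d\AR(T^\K)\le2d^2\GR(T)\qquad\text{and}\qquad\df(\vx)\le|\vr|/A.\]
Let a superscript $(m)$ denote the degree-$m$ part of the Taylor series at $\vx$. The degree-$d$ part of $T(\vx+\vy)$ is $T(\vy)$, and $g_{ij}(\vx)=0$. Hence
\[\langle w,T(\vy)\rangle=\sum_{i,j}\sum_{m=1}^dg_{ij}^{(m)}(\vy)\,\langle w,h_{ij}^{(d-m)}(\vy)\rangle+\langle w,R^{(d)}(\vy)\rangle.\]
The double sum has rank at most $d|\vr|$ as a polynomial in $(\vy,w)$.

For the last term, apply Lemma~\ref{lem:taylor} with $U=E=(\K^n)^d$ and every $L_i$ the identity. This gives a $d$-linear map $R'$ with $R'(\vy,\dots,\vy)=d!\,R^{(d)}(\vy)$ and $\GR(R')\le2^d|\vr|/A$. The characteristic exceeds $d$, so we may divide by $d!$. By \eqref{eq:overK}, the last term therefore has rank at most
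\[\PR(R')\le d\,4^d|\vr|/A\le|\vr|.\]

Thus $\rk(T^\K)\le k|\vr|\le2k^3\GR(T)$, and Lemma~\ref{lem:ext} gives $\rk(T)\le16k^5\GR(T)$. Finally, $q\ge k$ implies $\theta^d\le e$. So $\GR(T)\le ek^2\AR(T)$ by Theorem~\ref{theo:GR}, and $16e<44$. \qed

\subsection{Polarization}
Let $P$ have degree $k\ge2$ over a finite field of characteristic greater than $k$. Its $k$-fold finite difference $P^\circ(x_1,\dots,x_k)=\Delta_{x_1}\cdots\Delta_{x_k}P$ is a $k$-tensor, and $P^\circ(x,\dots,x)$ is $k!$ times the degree-$k$ part of $P$. Hence Theorem~\ref{main:schmidt} gives
\begin{equation}\label{eq:polar}
\rk(P)\le\rk(P^\circ)\le44k^7\AR(P^\circ).
\end{equation}
We also use Weyl's inequality, in the form $|\E_x\chi(P(x))|\le q^{-\AR(P^\circ)/2^{k-1}}$ (see \cite{GW11} or \cite[Section 8.2]{MZ22}).

\subsection{Proof of Corollary~\ref{cor:equi}}
We may assume $r>0$, so that no nontrivial combination $a\cdot P$ is constant. By orthogonality of characters,
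\[\Pr_x[P(x)=0]-q^{-m}=q^{-m}\sum_{a\ne0}\E_x\chi(a\cdot P(x)).\]
The terms with $\deg(a\cdot P)=1$ vanish. If $a\cdot P$ has degree $j$ with $2\le j\le k$, then Weyl's inequality and \eqref{eq:polar} bound the absolute value of its expectation by $q^{-r/(22j^72^j)}\le q^{-r/(22k^72^k)}$. \qed

\subsection{Proof of Corollary~\ref{cor:gowers}}
By the definition of the Gowers norm, $\|f\|_{U^k}^{2^k}=p^{-\AR(P^\circ)}$. Let $r=\rk(P)$, and write $P=\sum_{j=1}^rg_jh_j+P_0$ with $g_j$, $h_j$ and $P_0$ of degree less than $k$. The identity
\[\omega^{gh}=\frac1p\sum_{a,b\in\F_p}\omega^{ah+bg-ab}\]
expresses $f$ as a linear combination of phases of degree less than $k$, with coefficients whose absolute values sum to $p^r$. Taking the inner product with $f$ gives $1\le p^r\|f\|_{u^k}$. By \eqref{eq:polar},
\[\|f\|_{u^k}\ge p^{-44k^7\AR(P^\circ)}=\|f\|_{U^k}^{\,44k^72^k}.\]

For the last assertion, take $n=1$ and $P(x)=x^k$. Then $\AR(P^\circ)\le1$, so $\|f\|_{U^k}\ge p^{-1/2^k}$. Weil's bound for exponential sums gives $\|f\|_{u^k}\le(k-1)p^{-1/2}$. Letting $p\to\infty$ shows that any valid exponent is at least $2^{k-1}$. \qed

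\end{document}
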